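\documentclass[10pt,a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\spec}{Spec}

\def\OO{{\mathcal O}}
\def\sI{{\mathcal I}}
\def\sH{{\mathcal H}}
\def\im{{\mathfrak m}}
\def\ia{{\mathfrak a}}
\def\PP{{\bf P}}
\def\AA{{\bf A}}
\def\eps{\varepsilon}
\def\fini{{$\quad\quad\Box$}\medskip}

\begin{document}

\title[Powers of general forms]{Powers of general forms and the size of fibers of general projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
If $I$ is generated by $n+1+c$ general forms of degree $d$ in $n+1$ variables, then $\reg (I^t)=dt+\eps$ for large $t$. We determine the growth of this constant in characteristic zero: for fixed $c\geq 1$ and any $d\geq \sqrt n$, it is asymptotic to $2\sqrt n/\log_2 n$. The upper bound holds on every smooth projective variety of dimension $n$. We also show that the fibers of a general linear projection of such a variety to $\PP^{n+c}$ have length and multiplicity at most $2^{\sqrt n+O(n^{1/4})}$. The leading term of this exponent is optimal. Both results come from a study of finite schemes that move in large families.
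\end{abstract}

\section{Introduction}

Kodiyalam \cite{Ko} and Cutkosky, Herzog and Trung \cite{CHT} discovered that the regularity of the powers of a graded ideal $I$ eventually follows a linear law. If $I$ is generated by forms of degree $d$ and is primary to the irrelevant ideal, this law reads
$$
\reg (I^t)=dt+\eps (I),\qquad t\gg 0 .
$$
Eisenbud and Harris \cite{EH} identified $\eps (I)$ with the largest regularity of a fiber of the morphism given by the generators. H\`a \cite{Ha} and Chardin \cite{Ch} then treated arbitrary ideals generated in one degree, where stalks take the place of fibers.

These descriptions do not give the size of the constant in the most basic case, that of general forms. For $n+1$ general forms in $n+1$ variables, the constant is $n(d-1)$. For $n+2$ general forms, Eisenbud and Harris derived a bound linear in $n$, valid for $n\leq 14$, from the work of Mather \cite{Ma}. They stressed that they could say no more, even in a polynomial ring. A conjecture of Beheshti and Eisenbud \cite{BE} proposes the bound $n/c$ for $n+1+c$ general linear forms on a smooth variety of dimension $n$, and this value is reached in examples with $c=1$.

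We show that for forms of higher degree the constant is far smaller, and we find its asymptotic value. Throughout, the base field $k$ is algebraically closed of characteristic zero, and logarithms are in base $2$.

\begin{thm}\label{main}
There is a function $\kappa$, with $\kappa (n)\leq (2+o(1))\sqrt n/\log n$, for which the following hold.

(i) Let $R$ be the homogeneous coordinate ring of a smooth projective variety of dimension $n$. Let $c\geq 1$ and $d>\kappa (n)$. If $I\subset R$ is generated by $n+1+c$ general forms of degree $d$, then $\eps (I)\leq \kappa (n)$.

(ii) Fix $c\geq 1$. If $I\subset k[x_0,\ldots ,x_n]$ is primary to the irrelevant ideal and generated by $n+1+c$ forms of degree $d\geq 2$, then $\eps (I)\geq (2-o(1))\sqrt n/\log n$. The error term depends only on $n$ and $c$.
\end{thm}

\begin{cor}
Fix $c\geq 1$, and let $I\subset k[x_0,\ldots ,x_n]$ be generated by $n+1+c$ general forms of degree $d\geq \sqrt n$. Then, as $n\to\infty$ and uniformly in $d$,
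$$
\eps (I)\sim \frac{2\sqrt n}{\log n}.
$$
\end{cor}

We do not prove the upper bound for $2\leq d\leq \kappa (n)$; see Remark \ref{smalld}.

The constant $2$ is dictated by the length of the longest fiber. This length is the subject of a second problem. In small dimension, the fibers of a general linear projection of a smooth $n$-fold to $\PP^{n+c}$ have length at most $n/c+1$. In large dimension, Lazarsfeld \cite[7.2.17]{La} found points whose multiplicity is of order $2^{\sqrt n}$, and Beheshti and Eisenbud deduced that the lengths are nearly as large. They observed that no upper bound in terms of $n$ and $c$ was known. Our second result shows that these examples have the right exponent.

\begin{thm}\label{length}
There is an absolute constant $C$ with the following property. Let $X\subset \PP^r$ be a smooth projective variety of dimension $n$, let $c\geq 1$, and let $\pi :X\to \PP^{n+c}$ be a general linear projection. Then the length of every fiber of $\pi$, and the multiplicity of every point of $\pi (X)$, are at most
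$$
2^{\sqrt n+Cn^{1/4}} .
$$
For fixed $c$, fibers of length at least $2^{\sqrt n-O(\log n)}$ occur on the Veronese varieties.
\end{thm}

The preprint \cite{Ra} of Ran states an asymptotic bound $2^{\sqrt n+1}$ for the length when $X$ is nondegenerate and $n+c\leq r/2$. That estimate is finer than ours in its range. Theorem \ref{length} makes no assumption on the embedding, it also bounds multiplicities, and its proof is independent of \cite{Ra}. We neither use nor prove the conjecture of Beheshti and Eisenbud. Together with Mather's bound on coranks, it would directly give only $2^{O(\sqrt n\log n)}$ for the length.

The difficulty with linear projections is that linear forms are too few to deform a complicated fiber freely. We get around it through the following statement.

\begin{thm}\label{hilb}
In the setting of Theorem \ref{length}, a fiber of length $\ell$ lies on an irreducible component of $\Hilb^\ell (X)$ of dimension at least $(n+c)(\ell -1)$.
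\end{thm}

The main theorem of \cite{BE} amounts to the same inequality for the tangent space to the Hilbert scheme; see also \cite{BE2}. The new step is to integrate enough tangent vectors. We do so by slicing the total space of a flat family along graphs of functions on $X$.

Sections 3 and 4 are local. They bound the multiplicity of a system of equations that satisfies few conditions, and show that the quotient algebra is spanned by short products of few elements. Section 5 applies this to finite schemes in large families. The three theorems are proved in Sections 6 and 7.

Several ideas are borrowed. The first order argument in Proposition \ref{slice} is that of \cite{Ma} and \cite{BE}, and Lemma \ref{lower} is a variant of the examples in \cite{La} and \cite{BE}. The local problem of Section 3 goes back to Gabrielov and Khovanskii \cite{GK}, and Pukhlikov \cite{Pu} gave a bound $\exp (O(\sqrt a))$ for it in codimension $a$. Counting conditions one equation at a time is a standard device. The tabulation of blocks in Section 4 is familiar from the theory of addition chains \cite{Pi}.

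\section{Notations and general setup}

Let $X\subset \PP^r$ be a smooth irreducible projective variety of dimension $n\geq 1$, with homogeneous coordinate ring $R$. We attach three numbers to a finite subscheme $Z\subset X$:

-- its length $\ell (Z)$;

-- its multiplicity $e(Z)$, the sum of the Hilbert--Samuel multiplicities of the ideal of $Z$ in the local rings of $X$;

-- the least $\mu$ such that $Z$ imposes independent conditions on forms of degree $\mu$, denoted $\rho (Z)$.

One has $\ell (Z)\leq e(Z)$. Let $x_0$ be a linear form that vanishes at no point of $Z$, and let $V$ be the image of $R_1/x_0$ in $\OO_Z$. Write $V^\mu$ for the span of the products of $\mu$ elements of $V$. The spaces $V^\mu$ increase strictly until they fill $\OO_Z$, and $\rho (Z)$ is the first exponent for which they do.

\begin{thm}[{\cite[1.1 and 2.2]{EH}, \cite[6.11 (iv)]{Ch}}]\label{fibers}
Let $I\subset R$ be generated by forms $F_0,\ldots ,F_m$ of degree $d$ with no common zero on $X$, and let $\phi :X\to \PP^m$ be the finite morphism they define. Then $\reg (I^t)=dt+\eps (I)$ for $t\gg 0$, where $\eps (I)$ is the maximum of $\rho (Z)$ over the fibers $Z$ of $\phi$.
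\end{thm}

We count conditions by means of transcendence degrees. Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $k$. For a field $k\subset K\subset \Omega$ and a vector $v\in \Omega^m$, set
$$
\codim (v/K):=m-\td_K K(v).
$$
This is the codimension of the smallest $K$-variety through $v$. It does not decrease when $K$ is enlarged, and it does not change when $K$ is replaced by its algebraic closure. Moreover,
$$
\codim ((v,w)/K)=\codim (v/K)+\codim (w/K(v)).
$$
If $\codim (v/K)=0$, we say that $v$ is generic over $K$. Finally, the vectors $\partial v$, for $\partial$ a $k$-derivation of $\Omega$, form an $\Omega$-subspace of $\Omega^m$ of codimension $\codim (v/k)$.

We write $\OO$ for the local ring of $\Omega [z_1,\ldots ,z_n]$ at the origin and $\im$ for its maximal ideal. For a fixed integer $N$, let $J\subset \OO$ be the space of polynomials of degree at most $N$ without constant term. It is identified with a power of $\Omega$ through the monomial basis.

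\section{Systems of equations that satisfy few conditions}

We first estimate the effect of one new equation on the multiplicity.

\begin{lemma}\label{cut}
Let $K\subset \Omega$ be algebraically closed. Let $Y$ be the quotient of $\OO$ by a regular sequence of polynomials with coefficients in $K$, and suppose $\tau :=\dim Y\geq 1$. Let $1\leq D\leq N$, and let $g\in J$ satisfy
$$
\codim (g/K)<\binom{\tau +D}{D}-1 .
$$
Then $g$ is a nonzerodivisor on $Y$, and $e(Y/gY)\leq D\, e(Y)$.
\end{lemma}

{\it Proof.} Let $B$ be the quotient of $Y$ by a minimal prime. Consider the exceptional prime divisors $E$ of the normalized blow-up of the maximal ideal of $B$. Let $v_E$ be their valuations and $d_E$ their degrees with respect to the pull-back of $\OO (1)$. Since $K$ is algebraically closed, these data are defined over $K$. By the degree formula of Rees \cite{Re},
$$
e(B)=\sum_E d_Ev_E(\im ),\qquad e(B/hB)=\sum_E d_Ev_E(h)\quad \hbox{for } 0\neq h\in \im B .
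$$

Choose linear forms $l_1,\ldots ,l_\tau$ that generate a reduction of $\im B$. They map each $E$ finitely onto $\PP^{\tau -1}$. So a nonzero polynomial in the $l_i$ whose lowest part has degree $j$ has value $jv_E(\im )$. The subspace
$$
\{ h\in J\ \vert\ v_E(h)>Dv_E(\im )\}
$$
therefore meets the space of polynomials in the $l_i$ with terms of degrees $1,\ldots ,D$ only in $0$. Its codimension is at least $\binom{\tau +D}{D}-1$. It is defined over $K$, so it does not contain $g$.

Thus $v_E(g)\leq Dv_E(\im )$ for all $E$. In particular $g\neq 0$ in $B$, and $e(B/gB)\leq D\, e(B)$. As $Y$ is Cohen--Macaulay, $g$ is a nonzerodivisor on $Y$. The inequality follows by summing over the minimal primes with the associativity formula.\fini

\begin{pro}\label{mult}
There is an absolute constant $C_0$ with the following property. Set $M(a):=2^{\sqrt a+C_0a^{1/4}}$. Let $c\geq 0$ and $g=(g_1,\ldots ,g_{n+c})\in J^{n+c}$, and suppose that $a:=\codim (g/k)<N$. Then, after reordering the $g_j$:

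(i) the ideal $(g_1,\ldots ,g_n)$ is $\im$-primary, of colength at most $M(a)$;

(ii) for some $q\leq \sqrt a$, the ring $\OO /(g_1,\ldots ,g_{n-q})$ is regular of dimension $q$.
\end{pro}

{\it Proof.} Order the $g_j$ one after the other, so that
$$
a_j:=\codim (g_j/k(g_1,\ldots ,g_{j-1}))
$$
is as small as possible among the remaining choices. Then $a_1\leq a_2\leq \cdots$ and $\sum a_j=a$. For $1\leq \tau \leq n$, put $b_\tau :=a_{n+1-\tau}$, and let $D_\tau$ be the least $D\geq 1$ with $b_\tau <\binom{\tau +D}{D}-1$. One has $D_\tau \leq a+1\leq N$.

Apply Lemma \ref{cut} for $\tau =n,n-1,\ldots ,1$. It shows that $g_1,\ldots ,g_n$ is a regular sequence, of colength at most $\prod_\tau D_\tau$.

Let $q_D$ be the number of indices $\tau$ with $D_\tau >D$. Since $b_\tau$ is nonincreasing, these indices are $1,\ldots ,q_D$, and each of them satisfies
\begin{equation}\label{b}
b_\tau \geq \binom{q_D+D}{D}-1\geq \frac{q_D^D}{D!}.
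\end{equation}
Hence $q_D\leq (D!\, a)^{1/(D+1)}$. In particular $q:=q_1$ is at most $\sqrt a$. The complete intersection $\OO /(g_1,\ldots ,g_{n-q})$ has multiplicity one, which proves (ii).

For (i), we use
$$
\sum_\tau \log D_\tau \leq q_1+q_2+q_3+q_4\log (a+1).
$$
The last two terms are $O(a^{1/4})$. It remains to see that $q+p\leq \sqrt a+2a^{1/4}$, where $p:=q_2\leq q$. This is clear if $p^2\leq 4q$. Otherwise (\ref{b}) gives
$$
a\geq (q-p)q+\frac{p^3}{2}\geq q^2+\frac{p^3}{4},
$$
so that $q\leq \sqrt a-p^3/(8\sqrt a)$. The function $p-p^3/(8\sqrt a)$ is less than $2a^{1/4}$ for $p\geq 0$, and the claim follows.\fini

\begin{remark}\rm
For $c=0$, this bounds the multiplicity at the origin of the general member of any irreducible family of codimension $a$ of systems of $n$ equations. The systems whose linear part has corank at least $q$ form a family of codimension $q^2$, and they have multiplicity at least $2^q$. So $\sqrt a$ is the correct leading term of the exponent in the problem studied in \cite{GK} and \cite{Pu}.
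\end{remark}

The colength can be exponential in $\sqrt a$, but the nilpotency index of $\im$ is polynomial in $a$.

\begin{lemma}\label{nil}
In the setting of Proposition \ref{mult}, assume $c\geq 1$. Then $\im^{(a+1)^2}\subset (g_1,\ldots ,g_{n+c})$.
\end{lemma}

{\it Proof.} Let $\ia :=(g_1,\ldots ,g_{n+c})$. We first show that $\im^{a+1}$ is integral over $\ia$. If it is not, the valuative criterion gives a nonzero arc $\gamma \in (T\,\Omega [[T]])^n$ with
$$
g(\gamma )\equiv 0\ \bmod T^{m},\qquad m:=(a+1)\ord \gamma +1 .
$$
We may assume that the first coordinate of $\gamma$ has order $\ord \gamma$.

The Jacobian matrix $Dg(\gamma )$ has $n+c$ rows and $n$ columns. So there is a row vector $\lambda \in \Omega [[T]]^{n+c}$ with $\lambda \, Dg(\gamma )=0$ and with some entry $\lambda_i$ a unit. Let $\partial$ be a $k$-derivation of $\Omega$, acting on coefficients. Then
$$
(\partial g)(\gamma )+Dg(\gamma )\,\partial \gamma \equiv 0\ \bmod T^m .
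$$
Hence the linear map $J^{n+c}\to \Omega [T]/(T^m)$ given by $h\mapsto \lambda \cdot h(\gamma )$ kills every $\partial g$. Its rank is therefore at most $a$. But the vectors with $i$-th entry $z_1^j$, for $1\leq j\leq a+1$, and other entries $0$, have images of distinct orders less than $m$. This is a contradiction.

Now pass to the regular ring of dimension $q\leq \sqrt a$ given by Proposition \ref{mult} (ii). If $q=0$, then $\ia =\im$. If $q\geq 1$, the Brian\c con--Skoda theorem \cite[13.3.3]{HS} says that in this ring the integral closure of $\ia^q$ is contained in $\ia$. Thus $\im^{q(a+1)}\subset \ia$.\fini

\section{Spanning an algebra by short products}

With $a$ elements one can form $\binom{a+\mu}{\mu}$ monomials of degree at most $\mu$. This number reaches $2^{\sqrt a}$ when $\mu$ is about $2\sqrt a/\log a$. We show that this degree is also sufficient for the algebras of Section 3.

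\begin{pro}\label{span}
There is a nondecreasing function $\kappa \geq 1$, with $\kappa (a)\leq (2+o(1))\sqrt a/\log a$, that has the following property. Let $(A,\im )$ be a finite local $\Omega$-algebra of embedding dimension at most $\sqrt a$ and of length at most $M(a)$, with $\im^{(a+1)^2}=0$. Then $A$ has a subset $B$ of at most $a$ elements such that the monomials of degree at most $\kappa (a)$ in $B$ span $A$.
\end{pro}

{\it Proof.} For any $a$, a minimal set of generators of $\im$ works with degree $M(a)$. So only the asymptotic estimate needs proof, and monotonicity is then obtained by taking maxima.

Let $q\leq \sqrt a$ be the embedding dimension. Choose general generators $z_1,\ldots ,z_q$ of $\im$. Let $\Delta$ be the set of monomials outside the generic initial ideal of the ideal defining ${\rm gr}_\im A$. The monomials of $\Delta$ form a basis of $A$, and $\Delta$ is closed under division. In characteristic zero, generic initial ideals are strongly stable \cite[15.20 and 15.23]{Ei}. This means that $z_iu\in \Delta$ implies $z_ju\in \Delta$ for $j>i$. We will write every $u\in \Delta$ as a short product of monomials from a small set $B$.

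{\it Blocks.} Fix an integer $b\geq 2$. Split the variables into $m=\lceil q/b\rceil$ consecutive blocks, all of size $b$ except possibly the first. Set $\beta (\sigma ):=\log \binom{\sigma +b}{b}$.

Let $u\in \Delta$ have degree $\sigma_i$ in the $i$-th block. For each $i<m$, take any monomial of degree at most $\sigma_i$ in the block $i+1$. The product of these monomials is obtained from a divisor of $u$ by moving variables to the right, so it belongs to $\Delta$. Hence $\sum_{i<m}\beta (\sigma_i)\leq \log M(a)$. Also $\sigma_m<(a+1)^2$, so that
\begin{equation}\label{entropy}
\sum_{i=1}^m\beta (\sigma_i)\leq \log M(a)+2b\log (a+1).
\end{equation}

{\it Coding one block.} Let $y$ be a monomial of degree $\sigma$ in one block. As long as its degree is at least $2b^2$, write it as a squarefree monomial times a square, and continue with the square root. This gives
$$
y=v_0\, v_1^2\cdots v_{j-1}^{2^{j-1}}\, w^{2^j},\qquad v_0,\ldots ,v_{j-1}\hbox{ squarefree},\quad \deg w<2b^2 .
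$$
Record each $v_i$ by a binary word made of a $0$ followed by its $b$ exponents. Then record $w$ by a word made of three parts: a $1$; the degree of $w$, on $\lceil \log (2b^2)\rceil$ bits; and the rank of $w$ among the monomials of its degree, on $\lceil \beta (\deg w)\rceil$ bits. The lengths of all these words are bounded in terms of $b$.

For $x\geq b^2$ one has
$$
\binom{2x+b}{b}\Big/ \binom{x+b}{b}=2^b\prod_{i=1}^b\Big( 1-\frac{i}{2(x+i)}\Big) \geq 2^{b-1}.
$$
So each extraction of a square root lowers $\beta$ of the degree by at least $b-1$. Therefore $j(b-1)+\beta (\deg w)\leq \beta (\sigma )$, and the words recording $y$ have total length at most
$$
\frac{b+1}{b-1}\,\beta (\sigma )+2\log b+4 .
$$

{\it Coding a monomial of $\Delta$.} Concatenate the words of the blocks of $u$, in order. By (\ref{entropy}), the resulting string has length at most $(\theta_b+o(1))\sqrt a$, where
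$$
\theta_b:=\frac{b+1}{b-1}+\frac{2\log b+4}{b}.
$$
Each word has a position, which consists of its block and its rank in that block. It stands for one of the factors $v_i^{2^i}$ or $w^{2^j}$, and $u$ is the product of all these factors. As degrees are less than $(a+1)^2$, the number of possible positions is at most $P:=\sqrt a\,(1+2\log (a+1))$.

A run of consecutive words can be decoded from its bits and the position of its first word. These two data thus determine the product of the corresponding factors. Set
$$
h:=\lfloor \log (a/P)\rfloor -1=\Big( \frac12 -o(1)\Big) \log a .
$$
Let $B$ be the set of products attached to runs of at most $h$ bits, as $u$ ranges over $\Delta$. Then $\vert B\vert \leq P\, 2^{h+1}\leq a$.

For large $a$, cut the string of $u$ greedily into runs of at most $h$ bits. Each run but the last has length $h-O_b(1)$. So $u$ is a product of at most $(2\theta_b+o(1))\sqrt a/\log a$ elements of $B$. Since $\theta_b\to 1$ as $b\to \infty$, this proves the estimate.\fini

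\section{Finite schemes that move in large families}

For a finite subscheme $Z\subset X_\Omega$, let $\td (Z)$ be the transcendence degree over $k$ of the residue field of the point it defines in the Hilbert scheme of $X$. Thus $\td (Z)$ is the dimension of the family of which $Z$ is the generic member.

\begin{thm}\label{key}
Let $c\geq 1$, and let $Z\subset X_\Omega$ be a nonempty finite subscheme of length $\ell$. Assume that:

(a) at each point $p$ of $Z$, the ideal of $Z$ is generated by $n+c$ elements together with a power of the maximal ideal of $p$;

(b) $\td (Z)\geq (n+c)(\ell -1)$.

\noindent Then $e(Z)\leq (n+1)M(n)$ and $\rho (Z)\leq \kappa (n)$.
\end{thm}

{\it Proof.} Choose general linear forms $x_0,\ldots ,x_n$ with coefficients in $k$. The map $(x_1/x_0,\ldots ,x_n/x_0)$ to $\AA^n$ is defined and \'etale at the points of $Z$, and it separates them. So it embeds $Z$ in $\AA^n_\Omega$ without changing the completed local rings. The image has only finitely many such liftings, hence $\td (Z)$ does not change either. We may therefore assume $Z\subset \AA^n_\Omega$. For the second claim, it is enough to show that polynomials of degree at most $\kappa (n)$ span $\OO_Z$.

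Let $p_1,\ldots ,p_s$ be the points of $Z$, let $\ell_i$ be the length at $p_i$, and let $\nu_i$ be the exponent in (a). Take $N$ larger than $(n+1)^2$ and than all the $\nu_i$, and set $w:=\dim J$. Let $K_0\subset \Omega$ be the algebraic closure of the field of definition of $Z$.

{\it Generic coordinates and generic equations.} Choose polynomial maps $\gamma_i:\AA^n\to \AA^n$ of degree at most $N$ with $\gamma_i(0)=p_i$, whose other coefficients are algebraically independent over $K_0$. They are \'etale at the origin. Let $\ia_i\subset \OO$ be the pull-back by $\gamma_i$ of the ideal of $Z$.

The space $\ia_i\cap J$ has dimension $w+1-\ell_i$. Choose $g=(g^1,\ldots ,g^s)$ generic over $K_0(\gamma )$ in $\prod_i(\ia_i\cap J)^{n+c}$. By (a), one has $\ia_i=(g^i)+\im^{\nu_i}$. So $g$ and $\gamma$ determine $Z$, and $K_0$ is algebraic over $k(g,\gamma )$. It follows that
$$
\td_k k(g,\gamma )=\td (Z)+snw+(n+c)(sw+s-\ell ).
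$$
The pair $(g,\gamma )$ has $s(n+c)w+sn(w+1)$ coordinates. By (b),
$$
\codim ((g,\gamma )/k)\leq n-(s-1)c .
$$
Set $a_i:=\codim (g^i/k)$. Since $\sum a_i\leq \codim (g/k)$, we obtain
\begin{equation}\label{budget}
\codim (\gamma /k(g))\leq n-m,\qquad \hbox{where } m:=(s-1)c+\sum_i a_i .
\end{equation}
In particular $m\leq n$, so $s\leq n+1$ and $a_i\leq n$.

{\it The multiplicity.} By Proposition \ref{mult}, the ideal $\ia_i$ contains a parameter ideal of colength at most $M(a_i)$. Hence $e(Z)\leq \sum M(a_i)\leq (n+1)M(n)$.

{\it The regularity.} Set $A_i:=\OO /(g^i)$ and $A:=\prod A_i$. The algebra $A$ is defined over $k(g)$ and maps onto $\OO_Z$. For $1\leq j\leq n$, let $\gamma^j$ be the $s$-tuple formed by the $j$-th coordinates of the $\gamma_i$, and let $\xi_j$ be its image in $A$. The image of $\xi_j$ in $\OO_Z$ is the $j$-th coordinate function.

The $n$ nonnegative integers $\codim (\gamma^j/k(g,\gamma^1,\ldots ,\gamma^{j-1}))$ add up to at most $n-m$, by (\ref{budget}). So at least $m$ of them vanish, and the corresponding $\gamma^j$ are jointly generic over $k(g)$. By Lemma \ref{nil}, polynomials of degree at most $N$ span each $A_i$. Hence $m$ of the $\xi_j$ form an $m$-tuple of elements of $A$ that is generic over $k(g)$.

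Consider the $m$-tuples in $A$ whose monomials of degree at most $\kappa (n)$ span $A$. They form an open set defined over $k(g)$, and it suffices to show that this set is not empty.

By Proposition \ref{mult} and Lemma \ref{nil}, Proposition \ref{span} applies to $A_i$ with $a=a_i$. It gives a subset $B_i\subset A_i\subset A$ with at most $a_i$ elements. Take all the $B_i$, together with the unit elements of $A_2,\ldots ,A_s$. This makes at most $s-1+\sum a_i\leq m$ elements. With $1$, they span a space that contains the unit element of every $A_i$. Their monomials of degree at most $\kappa (n)$ therefore span each $A_i$, hence $A$.\fini

\section{Fibers of general linear projections}

Set $W:=R_1$. For $f\in W^{n+c}$, let $Z_f\subset X$ be the zero scheme of $f$. Consider the projection given by linear forms $F_0,\ldots ,F_{n+c}$. Its fiber over the point $(1:y_1:\cdots :y_{n+c})$ is $Z_f$, where $f_j=F_j-y_jF_0$.

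By generic freeness and Noetherian induction, the set of $f$ with $Z_f$ finite and nonempty is a finite union of smooth irreducible locally closed strata $S$ with the following property. If $\sI$ is the ideal of the universal zero scheme in $X\times S$, then $\OO_{X\times S}/\sI^j$ is finite and flat over $S$ for all $j$. In particular $\ell (Z_f)$ and $e(Z_f)$ are constant on $S$.

We call a stratum {\it dominant} if the map
\begin{equation}\label{dom}
S\times W\times \AA^{n+c}\longrightarrow W^{n+c}\times W,\qquad (f,F_0,y)\longmapsto (f+F_0\, y,\ F_0)
\end{equation}
is dominant. Remove from $W^{n+c+1}$ the closures of the images of the other strata, and do the same for each coordinate chart of $\PP^{n+c}$. We see that every nonempty fiber of a general projection is a scheme $Z_f$ with $f$ in a dominant stratum.

\begin{pro}\label{slice}
Let $f$ be a general point of a dominant stratum $S$. Put $Z:=Z_f$ and $\ell :=\ell (Z)$. Then $[Z]$ lies on an irreducible closed subvariety $\sH \subset \Hilb^\ell (X)$ with the following properties:

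(i) $\dim \sH \geq (n+c)(\ell -1)$;

(ii) the geometric generic member $Z'$ of $\sH$ is locally defined by $n+c$ equations, and $e(Z')=e(Z)$.
\end{pro}

{\it Proof.} By generic smoothness, the differential of (\ref{dom}) is onto at a general point. So there is an $F_0\in W$, vanishing at no point of $Z$, such that
$$
T_fS+F_0\, k^{n+c}=W^{n+c}.
$$
Divide all forms by $F_0$. Let $A:=\OO_Z$, let $V\subset A$ be the image of $W$, and let $T\subset A^{n+c}$ be the image of $T_fS$. Then $T+k^{n+c}$ consists of all vectors with entries in $V$.

Let $AT$ be the submodule generated by $T$. The space $AT+k^{n+c}$ is stable under multiplication by $V$, and $V$ generates the algebra $A$. So this space is a submodule of $A^{n+c}$. As it contains the standard basis, it equals $A^{n+c}$. Therefore
\begin{equation}\label{AT}
\dim_k AT\geq (n+c)(\ell -1).
\end{equation}

We now construct a flat family of subschemes of $X$ with tangent space $AT$. Let $\Lambda$ be the product of the completed local rings of $X$ at the points of $Z$. Let $u=(u_\alpha )$ be formal coordinates on $S$ at $f$. The universal family is defined by a tuple $f(u)\in \Lambda [[u]]^{n+c}$, and we again write $\sI$ for the ideal it generates.

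Choose $h_1,\ldots ,h_\ell \in \Lambda$ lifting a basis of $A$, and introduce new variables $v=(v_{\alpha \beta})$. Let $\sI'\subset \Lambda [[v]]$ be the ideal generated by the $n+c$ elements obtained from $f(u)$ by the substitution
$$
u_\alpha =\sum_\beta v_{\alpha \beta}h_\beta .
$$
We claim that $\Lambda [[v]]/\sI'^j$ is finite and free over $k[[v]]$ for every $j$.

Indeed, it is the quotient of $Q:=(\Lambda [[u]]/\sI^j)[[v]]$ by the elements $\eta_\alpha :=u_\alpha -\sum_\beta v_{\alpha \beta}h_\beta$. The ring $Q$ is finite and free over $k[[u,v]]$. So each of its local factors is Cohen--Macaulay, with $(u,v)$ as a system of parameters. The sequence $(\eta ,v)$ has the same length as $(u,v)$ and generates the same ideal. It is therefore a regular sequence. Thus $v$ is a regular sequence on $Q/(\eta )$, with quotient of finite length, which proves the claim.

For $j=1$, we get a morphism $\spec k[[v]]\to \Hilb^\ell (X)$ that sends the closed point to $[Z]$. Let $\sH$ be the closure of its image. Embed the tangent space $\Hom (I_Z,A)$ into $A^{n+c}$ by evaluation at the $f_j$. The image of $\partial /\partial v_{\alpha \beta}$ is then $h_\beta \,\partial f/\partial u_\alpha$, so the image of the tangent map is $AT$.

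Restrict the morphism to a linear formal subspace of dimension $\dim AT$ on which the tangent map is injective. This gives a closed immersion into the completion of $\sH$ at $[Z]$. So (i) follows from (\ref{AT}).

The family is defined by $n+c$ equations at its closed points, hence at all its points. By the claim, the $j$-th powers of the ideals of $Z$ and $Z'$ have the same total colength for every $j$. This proves (ii).\fini

{\it Proof of Theorem \ref{hilb}.} By Proposition \ref{slice}, the conclusion holds for $Z_f$ when $f$ is general in a dominant stratum. The union of the components of $\Hilb^\ell (X)$ of dimension at least $(n+c)(\ell -1)$ is closed. So the conclusion holds on the whole stratum.\fini

The next lemma provides the long fibers. It needs no generality assumption.

\begin{lemma}\label{lower}
Let $\phi :\PP^n\to \PP^{n+c}$ be a morphism given by forms of degree $d\geq 2$, and assume $\sqrt n\geq c/2+1$. Then $\phi$ has a fiber of length at least $2^{\sqrt n-c/2-1}n^{-c}$.
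\end{lemma}

{\it Proof.} Put $q_0:=\lfloor \sqrt n-c/2\rfloor \geq 1$, so that $q_0(q_0+c)\leq n$. The Jacobian matrix of the forms has size $(n+1)\times (n+1+c)$, and its entries have positive degree. Its minors of size $n+2-q_0$ generate an ideal of height at most $q_0(q_0+c)$. They therefore vanish at some point $p\in \PP^n$.

By Euler's relation, the kernel of $d\phi_p$ has dimension $q$ with $q_0\leq q\leq n$. The local ring at $p$ of the fiber through $p$ is thus the quotient of $k[[z_1,\ldots ,z_q]]$ by $q+c$ elements of $\im^2$.

By semicontinuity, its length is at least that of the quotient by $\im^{q+1}$ and $q+c$ general elements of $\im^2$. The first $q$ of these general elements define an algebra of length $2^q$ in which $\im^{q+1}=0$. Each remaining element has zero $q$-th power in this algebra, so killing it divides the length by at most $q$. The length is therefore at least $2^qq^{-c}\geq 2^{q_0}n^{-c}$.\fini

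{\it Proof of Theorem \ref{length}.} Let $Z$ be a fiber of $\pi$. Since $\ell$ and $e$ are constant on strata, we may replace $Z$ by $Z_f$ with $f$ general in a dominant stratum. The scheme $Z'$ of Proposition \ref{slice} satisfies the hypotheses of Theorem \ref{key}. Hence
$$
\ell (Z)\leq e(Z)=e(Z')\leq (n+1)M(n)\leq 2^{\sqrt n+Cn^{1/4}}
$$
for an absolute constant $C$.

The multiplicity of $\pi (X)$ at the point $\pi (Z)$ is $e(Z)$ divided by the degree of $X\to \pi (X)$ \cite[4.3.6]{Fu}. So it obeys the same bound. The assertion on Veronese varieties is Lemma \ref{lower}.\fini

\section{Regularity of powers of general forms}

Slicing changes the position of a fiber in $\PP^r$, so Proposition \ref{slice} does not bound $\rho$. For forms of large enough degree we use another argument: a minimal obstruction already moves in a large family.\medskip

{\it Proof of Theorem \ref{main}.} (i) Write $\kappa :=\kappa (n)$. By Theorem \ref{fibers}, we must show that $\rho (Z)\leq \kappa$ for all fibers $Z$ of the morphism $\phi$ defined by the forms.

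This condition says that $R_\kappa$ generates the sheaf $\phi_*\OO_X(\kappa )$. As $\PP^{n+c}$ is proper, it is an open condition on tuples of forms with no common zero. We may therefore take $F_0,\ldots ,F_{n+c}\in R_d\otimes_k \Omega$ generic over $k$.

Suppose that a fiber $Z\subset X_\Omega$ has $\rho (Z)>\kappa$. After renumbering, it is defined by the forms $f_j=F_j-y_jF_0$, for some $y\in \Omega^{n+c}$. Let $p_1,\ldots ,p_s$ be its points.

For a tuple $\nu$ of nonnegative integers, let $Z_\nu \subset Z$ be the subscheme cut out at each $p_i$ by the $\nu_i$-th power of the maximal ideal. Choose $\nu$ minimal, for the product order, such that $\rho (Z_\nu )>\kappa$. We claim that
$$
\rho (Z_\nu )=\kappa +1 .
$$

Say $\nu_1\geq 1$. Let $A:=\OO_{Z_\nu}$, let $V\subset A$ be as in Section 2, and let $\im_1$ be the maximal ideal of the local factor of $A$ at $p_1$. We regard its powers as subspaces of $A$, with $\im_1^0$ the local factor itself. By minimality,
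$$
V^\kappa +\im_1^{\nu_1-1}=A .
$$
If $\nu_1=1$, then $V^\kappa$ has codimension one, and hence $V^{\kappa +1}=A$.

If $\nu_1\geq 2$, take $x\in \im_1^{\nu_1-2}$, and choose $x'\in V^\kappa$ with $x'-x\in \im_1^{\nu_1-1}$. For every $v\in V$ that vanishes at $p_1$, we have $vx=vx'\in V^{\kappa +1}$. The products $vx$ span $\im_1^{\nu_1-1}$, so again $V^{\kappa +1}=A$. This proves the claim.

Since $d\geq \kappa +1$, the scheme $Z_\nu$ imposes $\ell :=\ell (Z_\nu )$ independent conditions on forms of degree $d$. The tuple $f$ thus lies in a linear space of dimension $(n+c)(\dim R_d-\ell )$ that is defined over the field of definition of $Z_\nu$. On the other hand, $f$, $F_0$ and $y$ determine all the $F_j$. These two facts give
$$
(n+c)(\dim R_d-1)\leq \td_k k(f)\leq \td (Z_\nu )+(n+c)(\dim R_d-\ell ).
$$
So $Z_\nu$ satisfies hypothesis (b) of Theorem \ref{key}. It satisfies (a) by construction. Hence $\rho (Z_\nu )\leq \kappa$, a contradiction.

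(ii) Put $\eps :=\eps (I)$. By Theorem \ref{fibers}, every fiber imposes independent conditions on forms of degree $\eps$. For large $n$, Lemma \ref{lower} then gives
$$
\binom{n+\eps}{\eps}\geq 2^{\sqrt n-c/2-1}n^{-c}=2^{(1-o(1))\sqrt n}.
$$
Fix $0<\theta <2$, and let $\mu :=\lfloor \theta \sqrt n/\log n\rfloor$. Then
$$
\binom{n+\mu}{\mu}\leq \Big( \frac{3(n+\mu )}{\mu}\Big)^{\mu}=2^{(\theta /2+o(1))\sqrt n}.
$$
So $\eps >\mu$ as soon as $n$ is large in terms of $\theta$ and $c$.\fini

\begin{remark}\rm
The upper bounds in Theorems \ref{main} and \ref{length} are uniform in $c$. The proof of Theorem \ref{main} (ii) remains valid when $c$ varies with $n$, provided $c=o(\sqrt n/\log n)$. The asymptotic formula for $\eps (I)$ therefore holds in this range.
\end{remark}

\begin{remark}\label{smalld}\rm
Some hypothesis on $d$ is needed in Theorem \ref{main} (i). For $d=c=1$, there are smooth varieties of codimension two whose general projections have a fiber of length $n+1$ contained in a line \cite{BE}. For these, $\eps (I)\geq n$.

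Our proof uses the assumption $d>\kappa (n)$ only to make the conditions imposed by $Z_\nu$ independent. We expect the same asymptotic upper bound for every $d\geq 2$, but we have not proved it.
\end{remark}

\end{document}
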